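\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Fol}{\operatorname{F\text{\o}l}}

\title[Sharp integrability for free groups]{Sharp integrability of measure equivalence\\ with free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute, for every accessible group, the critical exponent for $L^p$ measure equivalence with the free group $F_2$. For example, $\Z^2*\Z$ is $L^p$ measure equivalent to $F_2$ if and only if $p<(3+\sqrt5)/2$. The obstruction comes from the way the edges of a tree separate a group with infinitely many ends.
\end{abstract}

\maketitle

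Many groups are measure equivalent to the free group $F_2$, among them all free products of two infinite amenable groups (see Gaboriau \cite{Ga}). Integrability conditions cut this class down. The problem of finding the best integrability of a coupling between two given groups was taken up by Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLT}, and sharp answers are known for many pairs of amenable groups \cite{DKLT,Co}. Much less is known for nonamenable groups (see \cite{BFS,DKLT2,EH}). Here we treat the case where one of the two groups is $F_2$.

A \emph{coupling} from $\Gamma$ to $\Lambda$ is a nonzero standard measure space $(\Omega,\mu)$ with commuting, free, measure-preserving actions of the two groups, together with fundamental domains $X_\Gamma$ and $X_\Lambda$ of finite measure. For $g\in\Gamma$ and $x\in X_\Lambda$, one element of $\Lambda$ returns $gx$ to $X_\Lambda$. The coupling is $(L^p,L^q)$ if the word length of this element is in $L^p(X_\Lambda)$ for each $g$, and the corresponding functions on $X_\Gamma$ are in $L^q$. It is an \emph{orbit equivalence} if $X_\Gamma=X_\Lambda$. The groups are \emph{$L^p$ measure equivalent} if they have an $(L^p,L^p)$ coupling. Throughout, groups are finitely generated and $1\le p,q<\infty$.

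A group is \emph{accessible} if it is the fundamental group of a finite graph of groups whose edge groups are finite and whose vertex groups are finite or one-ended. Every finitely presented group is accessible \cite{Du}. For a group $H$ with finite generating set $S$, let $\Fol_H(n)\in\mathbb N\cup\{\infty\}$ be the least size of a nonempty finite set $F\subset H$ with $|F\triangle Fs|\le |F|/n$ for all $s\in S$. We consider three conditions on $H$.
\begin{itemize}
\item[(N)] $H$ is virtually nilpotent, and its growth degree $d$ satisfies
\[ q-d<\frac{q-1}{p}. \]
\item[(F)] $H$ is not virtually nilpotent, and $\sum_n (\log\Fol_H(n))^p/n^2<\infty$.
\item[(F$'$)] $H$ is not virtually nilpotent, and $\log\Fol_H(n)=O(n^\alpha)$ for some $\alpha<1/p$.
\end{itemize}

\begin{theorem}\label{t:main}
Let $\Gamma$ be accessible. If there is an $(L^p,L^q)$ coupling from $\Gamma$ to $F_2$, then $\Gamma$ has infinitely many ends and each one-ended vertex group satisfies \textup{(N)} or \textup{(F)}. Conversely, such a coupling exists if $\Gamma$ has infinitely many ends and each one-ended vertex group satisfies \textup{(N)} or \textup{(F$'$)}.
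\end{theorem}

\begin{theorem}\label{t:oe}
If $H$ is one-ended and satisfies \textup{(N)}, then there is an $(L^p,L^q)$ orbit equivalence from $H*\Z$ to $F_2$.
\end{theorem}

For $p=q$, condition (N) reads $p<p_d$, where
\[ p_d=\tfrac12\Bigl(d+1+\sqrt{(d+1)^2-4}\Bigr). \]
Put $p(H)=p_d$ if $H$ is virtually nilpotent of growth degree $d\geq2$. If $H$ is not virtually nilpotent, define $p(H)\in[0,\infty]$ by
\[ 1/p(H)=\limsup_{n\to\infty}\ \log\log\Fol_H(n)/\log n. \]

\begin{corollary}\label{c:critical}
Let $\Gamma$ be accessible with infinitely many ends, and let $p(\Gamma)$ be the minimum of $p(H)$ over its one-ended vertex groups, or $\infty$ if there are none. Then $\Gamma$ is $L^p$ measure equivalent to $F_2$ when $p<p(\Gamma)$, and is not when $p>p(\Gamma)$. If no vertex group has intermediate growth, then $\Gamma$ is $L^p$ measure equivalent to $F_2$ if and only if every one-ended vertex group $H$ is virtually nilpotent with $p<p(H)$.
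\end{corollary}

For accessible groups, the only case left undecided is $p=p(\Gamma)$ when the minimum is attained only by groups of intermediate growth. This case cannot arise if, as conjectured by Grigorchuk and Pansu (see \cite{Gri}), every F\o lner function is polynomial or at least exponential. We do not treat inaccessible groups.

The closest earlier work is that of Bowen \cite{Bo}, whose main theorem states that an accessible group which is $L^1$ orbit equivalent to a free group is virtually free. Theorem~\ref{t:oe} with $p=q=1$ contradicts that statement. No result of \cite{Bo} is used below, and the proof of Theorem~\ref{t:oe} does not depend on Section~\ref{s:cuts}. Positive results on the invariance of hyperbolicity, for cobounded couplings which are $L^\infty$ in one direction, are proved in \cite{DKLT2}.

Condition (N) balances two costs. Cut $H$ into cells of diameter about $R$, and suppose that each cell is joined to the rest of a tree by a path with $L$ edges. A generator of $H$ leaves a cell with probability about $1/R$, which costs $L^p/R$ in one direction. The edges of the path have length about $R/L$ in $H$, which costs $R^{-d}L(R/L)^q$ in the other. Both costs can be made small exactly when (N) holds. In Section~\ref{s:cuts} we show that no coupling avoids these costs, although its two fundamental domains may be unrelated. The matching trees are built in Section~\ref{s:trees}, and the proofs are completed in Section~\ref{s:proof}.

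Here are some consequences of Corollary~\ref{c:critical}.
\begin{enumerate}
\item The groups $\Z^2*\Z$ and $\Z^3*\Z$ are $L^p$ measure equivalent to $F_2$ exactly when $p<(3+\sqrt5)/2$ and $p<2+\sqrt3$ respectively. As $p_d>d$, no finite exponent makes $F_2$ rigid.
\item For $2\le d<e$, the groups $\Z^d*\Z$ and $\Z^e*\Z$ are $L^p$ measure equivalent if and only if $p<p_d$. Indeed, $L^p$ measure equivalence is transitive \cite[Appendix~A]{BFS}, and only the second group is $L^{p_d}$ measure equivalent to $F_2$.
\item A finitely presented linear group which is $L^p$ measure equivalent to $F_2$ for every finite $p$ is virtually free, since linear groups do not have intermediate growth. The same rigidity holds for all accessible groups if and only if every group $H$ with $\log\Fol_H(n)\le n^{o(1)}$ is virtually nilpotent. For the ``only if'', consider $H*\Z$.
\end{enumerate}

\section{Tree models}\label{s:models}

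In this section we fix notation and restate the existence of a coupling in terms of random trees.

Each group has a finite symmetric generating set $S$ and the left-invariant word metric $d(\cdot,\cdot)$. Balls are written $B(x,r)$, and $V(r)=|B(1,r)|$. A virtually nilpotent group of growth degree $d$ has $cr^d\le V(r)\le Cr^d$ for $r\ge1$ \cite{Ba}, and $d\ge2$ if it is one-ended. For every other group, $V(r)/r^d\to\infty$ for all $d$ \cite{Gro,DW}. We also need the inequality of Coulhon and Saloff-Coste \cite{CS}, in the form
\begin{equation}\label{e:cs}
V(n)\le 2\Fol_H(n).
\end{equation}
To see this, let $F$ realize $\Fol_H(n)$. Then $|F\cap Fg|\ge|F|/2$ for $g\in B(1,n)$, while $\sum_g|F\cap Fg|=|F|^2$.

Random objects on a group $\Gamma$ are \emph{invariant} if their joint law is invariant under left translation. Choices made ``at random'' are uniform and independent, and we omit the words ``almost surely''. Suppose we have an invariant family of objects with nonnegative weights, and an equivariant rule which locates each object at a point of $\Gamma$. The \emph{density} of the weight is the expected total weight of the objects located at $1$. The density of the family is that of the weight $1$. The \emph{mass transport principle} (see \cite{BLPS}) says that densities do not depend on the rule. Indeed, if $f(g,h)$ is the expected weight located at $g$ by one rule and at $h$ by another, then $f(g,h)=f(1,g^{-1}h)$, and so $\sum_hf(1,h)=\sum_gf(g,1)$.

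A \emph{$(p,q)$--model} for $\Gamma$ is an invariant random triple $(T,\iota,\lambda)$ consisting of a tree $T$, a map $\iota$ from $\Gamma$ to the vertices of $T$, and a map $\lambda$ from the vertices of $T$ to $\Gamma$. We call $\lambda(y)$ the \emph{location} of $y$, and for an edge $e=\{y,y'\}$ we put $|e|=d(\lambda y,\lambda y')$. We require:
\begin{itemize}
\item[(M1)] the degrees in $T$ are bounded by a constant, and the vertices have finite density;
\item[(M2)] $\E\, d_T(\iota(1),\iota(g))^p<\infty$ for every $g\in\Gamma$; and
\item[(M3)] the weight $|e|^q$ on edges has finite density.
\end{itemize}
By numbering the vertices at each location at random, we may regard $T$ as a random graph on a subset of $\Gamma\times\mathbb N$.

\begin{lemma}\label{l:model}
\begin{enumerate}
\item An $(L^p,L^q)$ coupling from $\Gamma$ to $F_2$ gives a $(p,q)$--model.
\item Suppose $\Gamma$ has a $(p,q)$--model in which $T$ has no leaves, and paths of vertices of degree $2$ have length bounded by a constant. Then there is an $(L^p,L^q)$ coupling from $\Gamma$ to $F_2$.
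\item If moreover $T$ is $4$--regular and $\iota$ and $\lambda$ are inverse bijections, there is an $(L^p,L^q)$ orbit equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose $x\in X_{F_2}$ according to the normalized measure. Let $T$ be the orbit $F_2x$, with an edge from $y$ to $ty$ for each basis element $t$. Put $\lambda(y)=g$ when $y\in gX_\Gamma$, and let $\iota(g)$ be the point of $F_2x$ in $gX_{F_2}$. This triple is invariant because $\Gamma$ preserves the measure on $\Omega/F_2$. The vertices have density $\mu(X_\Gamma)/\mu(X_{F_2})$, and (M2) and (M3) are the two integrability conditions.

For (2), suppress the vertices of degree $2$, moving each $\iota(g)$ to a nearest remaining vertex. Then replace each vertex of degree $m>3$ by a tree on $m-2$ trivalent vertices with the same location. Make all choices at random. These operations involve boundedly many edges at a time, so we obtain a $(p,q)$--model with $T$ trivalent. Give $T$ a uniformly random proper edge colouring with three colours.

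Let $\Omega$ be the space of coloured models with a distinguished vertex $y$, and let $\mu$ be the law of the model times counting measure. The group $\Gamma$ acts by translation, and $\Lambda=\Z/2*\Z/2*\Z/2$ acts by moving $y$ along coloured edges. These actions are free, commute and preserve $\mu$. Their fundamental domains $\{\lambda(y)=1\}$ and $\{y=\iota(1)\}$ have finite measure, and (M2) and (M3) say that the coupling is $(L^p,L^q)$. Now restrict to the subgroup $F_2$ of index $2$ in $\Lambda$, using two translates of $X_\Lambda$ as its fundamental domain.

For (3), label the edges of $T$ uniformly at random as a Cayley graph of $F_2$, and define $\Omega$ in the same way. The two fundamental domains coincide.
\end{proof}

When $\Gamma$ is accessible, we write $\T$ for the Bass--Serre tree \cite{Se} of a decomposition as above, and we assume that the action on $\T$ is minimal. The vertex groups are finitely generated. An oriented edge $b$ of $\T$ has reverse $\bar b$ and points into a half-tree $\T_b$. Choose a representative $u$ of each orbit of vertices, and a representative $a$ of each orbit of oriented edges, starting at a representative vertex. For $v=gu$ and $b=ga$, put $Y_v=g\Gamma_u$ and $Y_b=g\Gamma_a$. Thus $Y_b$ is finite, and $Y_b\subset Y_v$ when $b$ starts at $v$. The coset $Y_v$ carries the word metric $d_v$ of $\Gamma_u$. For each oriented edge $b$, choose a point $z_b\in Y_b$ at random. The distances $d(z_b,z_{\bar b})$ are bounded.

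\section{Cutting along edges}\label{s:cuts}

We now derive the necessary conditions, which are collected in Corollary~\ref{c:ends} and Proposition~\ref{p:obstruction}. The first lemma is close in spirit to Bowen's extension of integrable orbit equivalences to spaces of ends \cite{Bo}.

\begin{lemma}\label{l:orient}
Let $(T,\iota,\lambda)$ be a $(p,q)$--model for $\Gamma$, and let $H\le\Gamma$ be one-ended. Then each edge of $T$ has exactly one side containing $\iota(h)$ for infinitely many $h\in H$. If each edge is oriented towards that side, then every vertex has exactly one outgoing edge.
\end{lemma}

\begin{proof}
Let $S$ generate $H$. Give an edge $e$ as weight the number of pairs $(g,s)\in\Gamma\times S$ for which $e$ separates $\iota(g)$ from $\iota(gs)$. By mass transport this weight has density $\sum_s\E\,d_T(\iota(1),\iota(s))<\infty$, so it is finite for every $e$. In the same way the fibres of $\iota$ are finite.

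The two sides of $e$ therefore partition $H$ into two sets joined by finitely many edges of its Cayley graph. Exactly one of them is infinite. A vertex $y$ has an outgoing edge, since otherwise $H$ would be a finite union of finite sets. It cannot have two, since the infinite side of one would lie in the finite side of the other.
\end{proof}

Following outgoing edges from any vertex gives a ray, and any two of these rays merge. We call the ray from $\iota(h)$ the \emph{ray of $h$}.

\begin{corollary}\label{c:ends}
If there is an $(L^p,L^q)$ coupling from $\Gamma$ to $F_2$, then $\Gamma$ has infinitely many ends.
\end{corollary}

\begin{proof}
Amenability is invariant under measure equivalence, so $\Gamma$ is not finite or two-ended. If $\Gamma$ were one-ended, Lemma~\ref{l:orient} with $H=\Gamma$ would select an end of each $F_2$--orbit in $\Omega$, compatibly with the action of $\Gamma$. This gives an $F_2$--equivariant map $\Omega/\Gamma\to\partial F_2$. But $F_2$ preserves a finite measure on $\Omega/\Gamma$ and none on $\partial F_2$.
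\end{proof}

For the rest of this section, $\Gamma$ is accessible with infinitely many ends and has a $(p,q)$--model. We fix a representative vertex $u$ whose stabilizer $H$ is one-ended, and a representative edge $a$ starting at $u$. Put
\[ W=\{g\in\Gamma\mid gu\in\T_a\}. \]

Nothing in the definition of a model relates $\iota$ to $\lambda$. The next lemma uses the separation of $\Gamma$ by the translates of $W$ to tie them together. Its proof is a distributional inequality of the kind introduced by Burkholder and Gundy \cite{BG}.

\begin{lemma}\label{l:match}
The map $\iota$ can be replaced by one with $\lambda\iota(g)\in gW$ for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
Fix an integer $k>2^{p+1}$. We first find $g_1,\dots,g_k\in\Gamma$ such that the sets $g_i^{-1}W^c$ are pairwise disjoint subsets of $W^c$. By minimality there is $\gamma$ with $\gamma u\in\T_a$. The half-tree $\gamma^{-1}\T_{\bar a}$ misses $u$, so it lies in $\T_b$ for some edge $b$ starting at $u$. The orbit $Hb$ is infinite, so we can choose $h_1,\dots,h_k\in H$ with the edges $h_ib$ distinct and different from $a$. Then $g_i^{-1}=h_i\gamma^{-1}$ will do. Note that $g_iW\subset W$.

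Let $\Delta(g)\in[0,\infty]$ be the distance in $T$ from $\iota(g)$ to $\lambda^{-1}(gW)$, and let $\delta_i=d_T(\iota(1),\iota(g_i))$. Let $t>0$, and suppose that $\Delta(1)>t$ and $\delta_i\le t/2$. Then $\iota(g_i)$ is at distance more than $t/2$ from $\lambda^{-1}(W)$. Hence $\Delta(g_i)>t/2$ and $\lambda\iota(g_i)\in W^c$. Translating by $g_i^{-1}$, we get
\[ \Prob\bigl(\Delta(1)>t/2,\ \lambda\iota(1)\in g_i^{-1}W^c\bigr)\ \ge\ \Prob(\Delta(1)>t)-\Prob(\delta_i>t/2). \]
The $k$ events on the left are disjoint, so
\[ k\,\Prob(\Delta(1)>t)\le\Prob(\Delta(1)>t/2)+\sum_i\Prob(\delta_i>t/2). \]
Multiply by $pt^{p-1}$ and integrate over $[0,N]$. The finite number $I=\E\min(\Delta(1),N)^p$ then satisfies $kI\le2^pI+2^p\sum_i\E\,\delta_i^p$. Letting $N\to\infty$ gives $\E\,\Delta(1)^p<\infty$.

Now move each $\iota(g)$ to a nearest vertex of $\lambda^{-1}(gW)$, chosen at random. Condition (M2) persists by the triangle inequality.
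\end{proof}

\begin{lemma}\label{l:restrict}
There are an integer $K\ge2$ and an $H$--invariant random triple $(T,\iota,\lambda)$, with $\iota$ defined on $H$ and $\lambda$ taking values in $H$, such that:
\begin{enumerate}
\item the degrees of $T$, the sizes of the fibres of $\iota$, and the distances $d(h,\lambda\iota(h))$ are at most $K$; and
\item conditions \textup{(M2)} and \textup{(M3)}, and the conclusion of Lemma~\ref{l:orient}, hold for $H$.
\end{enumerate}
Here distances and densities are those of $H$.
\end{lemma}

\begin{proof}
Start with a model as in Lemma~\ref{l:match}. For $v\in\Gamma u$, define $\rho_v\colon\Gamma\to Y_v$ as follows. If $gu=v$, then $\rho_v(g)=g$. Otherwise $\rho_v(g)=z_b$, where $b$ is the first edge of the geodesic from $v$ to $gu$. For a generator $s$ of $\Gamma$, we have $\rho_v(1)=\rho_v(s)$ unless $v$ lies on the geodesic from $u$ to $su$. For the finitely many $v$ on this geodesic, the two points range over finite sets. By equivariance and the triangle inequality, there is a constant $C$ with
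\begin{equation}\label{e:retract}
\sum_{v\in\Gamma u}d_v(\rho_v(g),\rho_v(g'))\le C\,d(g,g')\qquad(g,g'\in\Gamma).
\end{equation}

Keep $T$, restrict $\iota$ to $H$, and replace $\lambda$ by $\rho_u\lambda$. For $h\in H$ we have $\rho_u\lambda\iota(h)=z_{ha}\in h\Gamma_a$, which gives (1). Only (M3) remains to be checked. To an oriented edge $(y,y')$ of $T$ and a vertex $v\in\Gamma u$, assign the weight $d_v(\rho_v\lambda y,\rho_v\lambda y')^q$. If these objects are located at $\lambda y$, the density in $\Gamma$ is finite, by \eqref{e:retract} and (M3) for $\Gamma$. If they are located at $\rho_v\lambda y$, only those with $v=u$ can lie at $1$, and the density is the one in (M3) for $H$.
\end{proof}

From now on we use the triple of Lemma~\ref{l:restrict}.

\begin{lemma}\label{l:cells}
For each integer $M\ge1$ there is an invariant set of \emph{marked} edges of $T$, of density at most $1/M$, with the following property. Partition $H$ into \emph{cells}, putting $h$ and $h'$ together when no marked edge separates $\iota(h)$ from $\iota(h')$. Then every cell has between $M$ and $KM$ points.
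\end{lemma}

\begin{proof}
An edge $e$ lies on the rays of only finitely many $h$, so only finitely many edges precede $e$ on such rays. We may therefore argue recursively. Let $Q_e$ be the set of $h$ whose ray reaches $e$ without passing through a marked edge, and mark $e$ if $|Q_e|\ge M$. Then $|Q_e|\le K+(K-1)(M-1)\le KM$.

Consider the points whose ray contains no marked edge. Any finitely many of them lie in one set $Q_e$ with $e$ unmarked, so there are fewer than $M$ of them. An invariant finite subset of an infinite group is empty. Thus the sets $Q_e$ with $e$ marked partition $H$, and they are the cells. Locating each marked edge at a random point of its cell gives the bound on the density.
\end{proof}

\begin{proposition}\label{p:obstruction}
The group $H$ satisfies \textup{(N)} or \textup{(F)}.
\end{proposition}

\begin{proof}
Write $Q$ for the cell containing $1$, and put
\[ \tau(L)=\max_{s\in S}\Prob\bigl(d_T(\iota(1),\iota(s))>L\bigr). \]
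By (M2), we have $\sum_LL^{p-1}\tau(L)<\infty$ and $\tau(L)=o(L^{-p})$.

We first show that the series in (F) converges. For an integer $L\ge1$, take $M=K^{2L}$. If $s\notin Q$, then either $d_T(\iota(1),\iota(s))>L$, or $\iota(1)$ is within distance $L$ of a marked edge. At most $2K^{L+2}$ points of $H$ are mapped within distance $L$ of a given edge. By mass transport,
\[ \E\,\frac{|Qs\setminus Q|}{|Q|}=\Prob(s\notin Q)\le\tau(L)+2K^{2-L}. \]
Put $\epsilon_L=2|S|(\tau(L)+2K^{2-L})$. Then some set $F$ with $|F|\le K^{2L+1}$ has $|F\triangle Fs|\le\epsilon_L|F|$ for all $s$. So $\log\Fol_H(n)\le(2L(n)+1)\log K$, where $L(n)$ is the least $L$ with $\epsilon_L\le1/n$. If $2\le L\le L(n)$ then $n>1/\epsilon_{L-1}$. Therefore
\[ \sum_n\frac{L(n)^p}{n^2}\le p\sum_n\frac1{n^2}\sum_{L\le L(n)}L^{p-1}\le 2p+2p\sum_{L\ge2}L^{p-1}\epsilon_{L-1}<\infty. \]

Now let $H$ be virtually nilpotent, of growth degree $d\ge2$. Let $R$ be a large integer and take $M=R^d$. Fix $\kappa$, independent of $R$, with $V(\kappa R)\ge2KR^d$. As $|Q|\le KR^d$, there is $g\in B(1,\kappa R)$ with $\Prob(g\notin Q)\ge1/2$. Fix a geodesic $1=x_0,\dots,x_m=g$ in $H$. We discard two events.

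First, let $Z\subset H$ be the set of locations of endpoints of marked edges. Each point lies in $Z$ with probability at most $2/R^d$. For fixed $\delta\in(0,1)$ and large $R$, the $\delta R$--neighbourhood of the geodesic has at most $(2\kappa/\delta+1)V(2\delta R)\le C\delta^{d-1}R^d$ points. Since $d\ge2$, we can fix $\delta$ so that this neighbourhood meets $Z$ with probability at most $1/8$.

Second, fix $\epsilon>0$ and put $L=\epsilon R^{1/p}$. The probability that $d_T(\iota(x_i),\iota(x_{i+1}))>L$ for some $i$ is at most $\kappa R\,\tau(L)$. This is at most $1/8$ when $R$ is large.

With probability at least $1/4$, we have $g\notin Q$ and neither event occurs. In that case let $i$ be the first index with $x_{i+1}\notin Q$. Follow the path in $T$ from $\iota(x_i)$ towards $\iota(x_{i+1})$ until it first reaches a marked edge. This segment has at most $L$ edges. It lies in the component of $T$ minus the marked edges which contains $\iota(Q)$. It starts at a vertex located within $K$ of $x_i$ and ends at a vertex located in $Z$, so the sum of $|e|$ along it is at least $\delta R-K\ge\delta R/2$. By H\"older's inequality, the sum of $|e|^q$ along it is at least $(\delta R/2)^qL^{1-q}$.

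Distinct cells correspond to disjoint components. Locating the edges of each such component at a random point of its cell, we see that the density of $|e|^q$ is at least
\[ \frac14\cdot\frac{(\delta R/2)^qL^{1-q}}{KR^d}=c\,\epsilon^{1-q}R^{\,q-d-(q-1)/p}, \]
where $c>0$ does not depend on $\epsilon$ or $R$. Suppose that $q-d\ge(q-1)/p$. Then $q\ge2$, and the density is at least $c\,\epsilon^{1-q}$ for every $\epsilon>0$. This contradicts (M3), so (N) holds.
\end{proof}

\section{Trees on one-ended groups}\label{s:trees}

Invariant one-ended trees on amenable groups go back to \cite{BLPS}. We need them with control in both directions.

\begin{proposition}\label{p:trees}
Let $H$ be one-ended and satisfy \textup{(N)} or \textup{(F$'$)}. Let $A\subset H$ be an invariant random set which meets every ball of some fixed radius. Then there is a random tree $T$ with vertices located in $H$, invariant jointly with $A$, such that:
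\begin{enumerate}
\item the leaves of $T$ are the points of $A$, each located at itself, and all other vertices have degree at least $3$;
\item conditions \textup{(M1)} and \textup{(M3)} hold; and
\item $\E\bigl[\mathbf 1_{\{x,y\in A\}}\,d_T(x,y)^p\bigr]<\infty$ for all $x,y\in H$.
\end{enumerate}
\end{proposition}

An \emph{$r$--net} is a maximal subset of $H$ whose points are pairwise at distance at least $r$. To get an invariant one, give the points of $H$ independent uniform labels in $[0,1]$ and add points greedily in increasing order of label. This is well defined, because each point competes with boundedly many others, so that chains of competitors with decreasing labels are finite. An invariant $r$--net has density at most $1/V(r/3)$. All the random choices below are independent of $A$.

\begin{proof}[Proof of Proposition~\ref{p:trees} under \textup{(N)}]
Choose $\theta\in(0,1/p)$ with $q-d<\theta(q-1)$. Choose $m$ so that, for all $r\ge1$, a ball of radius $2r$ contains at most $m$ points of any $r$--net. Since $\theta p<1$, there is an integer $w\ge3$ such that $\sigma=18m/w$ satisfies $\sigma w^{\theta p}<1$. Put $r_k=w^k$ and $u_k=r_k^{1-\theta}$. We use the indices $k\ge k_0$, where $k_0$ will be fixed in Step~2. Until then, constants $C$ do not depend on $k$ or $k_0$.

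\emph{Step 1: a tree of nets.} We use the random projections of Calinescu, Karloff and Rabani \cite{CKR}, arranged in a hierarchy as in \cite{FRT}. Independently for each $k$, choose an invariant $r_k$--net $N_k$, a uniform radius $R_k\in[r_k,2r_k]$, and fresh uniform labels on $H$. Let $c_k(x)$ be the point of $N_k\cap B(x,R_k)$ with least label. If $c_k(x)\ne c_k(y)$, some point of $N_k$ lies in exactly one of $B(x,R_k)$ and $B(y,R_k)$. There are at most $2m$ candidates, so
\begin{equation}\label{e:ckr}
d(x,c_k(x))\le2r_k,\qquad\Prob(c_k(x)\ne c_k(y))\le2m\,d(x,y)/r_k.
\end{equation}

For each $z\in N_k$, take a vertex $(k,z)$ located at $z$, and join it by a path to $(k+1,c_{k+1}(z))$. The interior vertices of this path are located on a random geodesic from $z$ to $c_{k+1}(z)$, at the distances $\lfloor iu_k\rfloor$ from $z$ for which $i\geq1$ and $iu_k<d(z,c_{k+1}(z))$. The edges of the path, and its vertices other than the last, are said to have \emph{level} $k$. Call the resulting forest $T_0$. It has bounded degree, and each vertex has a parent, namely the next vertex on its path. A path of level $k$ has at most $Cr_k^\theta$ edges, each with $|e|\le2u_k$. The vertices of level $k$ have density at most $Cr_k^{\theta-d}$.

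Let $y,y'$ be vertices of level at most $k$ with $d(\lambda y,\lambda y')\le r_{k+1}$, chosen independently of the maps $c_j$ with $j\ge k+2$. We claim that, conditionally on everything else,
\begin{equation}\label{e:merge}
\E\,d_{T_0}(y,y')^p\le Cr_k^{\theta p}.
\end{equation}
For $j\ge k+1$, let $(j,z_j)$ and $(j,z'_j)$ be the ancestors of $y$ and $y'$. By \eqref{e:ckr} we have $d(\lambda y,z_j)\le4r_j$, and so $d(z_j,z'_j)\le9r_j$. Given $z_j$ and $z'_j$, the probability that $z_{j+1}\ne z'_{j+1}$ is thus at most $\sigma$. Hence $z_{k+1+i}\ne z'_{k+1+i}$ with probability at most $\sigma^i$. If $z_j=z'_j$, then $d_{T_0}(y,y')\le Cr_j^\theta$. Summing, and using $\sigma w^{\theta p}<1$, gives \eqref{e:merge}. In particular $T_0$ is connected.

\emph{Step 2: leaves.} A ball of radius $r\ge u_i$ contains at most $Cr^d/u_i$ vertices of level $i$. Indeed, if $r\le r_i$, it meets at most $C$ paths of level $i$, each in at most $Cr/u_i$ vertices. If $r>r_i$, it meets at most $C(r/r_i)^d$ paths, each having at most $Cr_i/u_i$ vertices.

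Let each vertex $y$ of $T_0$, of level $k$ say, pick at random two points of $A\cap B(\lambda y,u_k)$ which have not yet been picked. We proceed by increasing level, and within a level in the order of independent uniform labels. Any earlier vertex which picks a point of this ball has level at most $k$ and is located in $B(\lambda y,2u_k)$. There are at most $\sum_{i\geq k_0}Cu_k^d/u_i\le Cu_k^d/u_{k_0}$ such vertices. On the other hand the ball contains at least $cu_k^d$ points of $A$, once $k_0$ is large. So we can fix $k_0$ for which the procedure never fails.

Attach each picked point as a leaf to the vertex which picked it. For $x\in H$ put $\hat x=(k_0,c_{k_0}(x))$, and attach each remaining $x\in A$ as a leaf to $\hat x$. This defines $T$. It has bounded degree and satisfies (1).

\emph{Step 3: moments.} The vertices have finite density since $\theta<d$. The density of $|e|^q$ is at most
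\[ C+C\sum_kr_k^{\theta-d}u_k^q=C+C\sum_kr_k^{\,q-d-\theta(q-1)}<\infty. \]
For fixed $x,y\in H$, the distance $d_T(\hat x,\hat y)$ is in $L^p$, by \eqref{e:merge} with $k$ large. By mass transport, $x$ is picked by a vertex of level $k$ with probability at most $Cr_k^{\theta-d}$. This event, and the vertex concerned, do not depend on the maps $c_j$ with $j\ge k+2$. That vertex is located within $u_k+2r_{k_0}\le r_{k+1}$ of $\lambda\hat x$. So \eqref{e:merge} gives
\[ \E\bigl[\mathbf 1_{\{x\in A\}}\,d_T(x,\hat x)^p\bigr]\le C+C\sum_kr_k^{\theta-d+\theta p}. \]
This is finite because $\theta+\theta p<2\le d$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:trees} under \textup{(F$'$)}]
Take $\alpha\in(0,1/p)$ with $\log\Fol_H(n)\le Cn^\alpha$. Choose $\beta>1/(1-\alpha)$, and $\eta>0$ with $\alpha p+\eta<1$.

\emph{Step 1: partitions.} Suppose that $|F\triangle Fs|\le|F|/n$ for all $s\in S$. Give the points of $H$ independent uniform labels, and send each $x$ to the point of $xF^{-1}$ with least label. The fibres of this map form an invariant partition into subsets of left translates of $F$. The points $x$ and $xs$ are separated with probability at most $|F^{-1}\triangle sF^{-1}|/|F|\le1/n$.

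We apply this to two sets $F$. One realizes $\Fol_H(n)$. The other is a ball $B(1,r)$ with $V(r+1)\le(1+1/(2n))V(r)$. For large $n$ there is such a ball with $r\le n^\beta$. Otherwise we would have $\log V(n^\beta+1)\ge n^{\beta-1}/3$, whereas \eqref{e:cs} bounds the left side by $Cn^{\alpha\beta}$. For all $n$ we can therefore take $r\le Cn^\beta$.

For $k\geq1$, let $\mathcal P_k$ be the common refinement of these two partitions with $n=2^k$. Its parts have size at most $\exp(C2^{\alpha k})$ and diameter at most $C2^{\beta k}$. It separates $x$ from $y$ with probability at most $2^{1-k}d(x,y)$.

\emph{Step 2: classes.} Independently of the partitions, take invariant $2^{\eta k}$--nets $N_k$, and invariant nearest-point maps $c_k\colon H\to N_k$. Put $\pi_k=c_k\circ\dots\circ c_1$, so that $d(x,\pi_k(x))\le C2^{\eta k}$. For $k\geq 1$, say that $x$ and $y$ are in the same \emph{$k$--class} if $\pi_i(x)$ and $\pi_i(y)$ lie in the same part of $\mathcal P_i$ for every $i\ge k$. The $0$--classes are the points. Each $k$--class is a union of $(k-1)$--classes. We have three estimates.
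\begin{itemize}
\item A $k$--class has diameter at most $C2^{\beta k}$. By \eqref{e:cs}, it has size at most $\exp(C2^{\alpha k})$, for a larger $C$.
\item A $k$--class is a union of fibres of $\pi_k$, so the $k$--classes have density at most $1/V(2^{\eta k}/3)$. As $H$ is not virtually nilpotent, this tends to $0$ faster than any exponential in $k$.
\item Fixed points $x,y$ lie in different $k$--classes with probability at most
\[ \sum_{i\ge k}2^{1-i}\bigl(d(x,y)+C2^{\eta i}\bigr)=O\bigl(2^{-(1-\eta)k}\bigr). \]
\end{itemize}

\emph{Step 3: the tree.} We build a finite rooted tree for each class which meets $A$, starting with the points of $A$. Let $Q$ be a $k$--class, and suppose that exactly $j\ge1$ of the $(k-1)$--classes in $Q$ meet $A$. If $j=1$ we add nothing. Otherwise we join their roots by a random binary tree of depth $\lceil\log_2j\rceil$. Its $j-1$ new vertices are all located at one random point of $Q$, and its top vertex is the new root. Let $T$ be the union of these trees. By the third estimate $T$ is connected, and its vertices outside $A$ have degree $3$.

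The edges added at stage $k$ have $|e|\le C2^{\beta k}$. The vertices and edges added at that stage have at most twice the density of the $(k-1)$--classes. So the second estimate gives (M1) and (M3). If $x,y\in A$ lie in one $k$--class, then $d_T(x,y)\le\sum_{i\le k}C2^{\alpha i}\le C2^{\alpha k}$. The expectation in (3) is thus at most a constant times $\sum_k2^{\alpha pk}2^{-(1-\eta)k}$, which is finite.
\end{proof}

\section{Proofs of the theorems}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The first assertion follows from Lemma~\ref{l:model}(1), Corollary~\ref{c:ends} and Proposition~\ref{p:obstruction}.

For the converse we replace each vertex $v$ of $\T$ by a tree $T_v$. If $\Gamma_v$ is finite, let $T_v$ be a single vertex, located at a random point of $Y_v$. Otherwise let $A_v\subset Y_v$ be the set of points $z_b$ with $b$ starting at $v$. The sets $Y_b$ for these edges $b$ cover $Y_v$, with bounded multiplicity and bounded diameter. So we may take $T_v$ to be the tree given by Proposition~\ref{p:trees} for $A_v\subset Y_v$, using independent choices for different $v$.

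For an edge $b$ starting at $v$, let $y_b$ be the leaf $z_b$ of $T_v$, or the only vertex of $T_v$ when $\Gamma_v$ is finite. Join $y_b$ to $y_{\bar b}$, once for each unoriented edge of $\T$. The result is a $\Gamma$--invariant random tree $T$. Fix an oriented edge $a$ and put $\iota(g)=y_{ga}$.

The new edges have bounded $|e|$, and boundedly many of them meet any vertex. The inclusions of the vertex groups in $\Gamma$ are Lipschitz. So (M1) and (M3) hold. For fixed $g$, the path from $\iota(1)$ to $\iota(g)$ passes through a fixed finite set of trees $T_v$. In each of them it runs from $y_b$ to $y_{b'}$, for fixed edges $b$ and $b'$. Since $Y_b$ and $Y_{b'}$ are finite, (M2) follows from Proposition~\ref{p:trees}(3).

By minimality $\T$ has no leaves, and hence neither has $T$. A leaf of an infinite tree $T_v$ is adjacent to a vertex of degree at least $3$. Paths of vertices of degree $2$ in $\T$ have bounded length, since $\T$ is cocompact and is not a line. The same is therefore true in $T$, and Lemma~\ref{l:model}(2) gives the coupling.
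\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:oe}]
We make the tree regular by sliding edges, a device used in the theory of cost (see Hjorth \cite{Hj}).

Take the tree built in Section~\ref{s:trees} under (N), with $A=H$. Contract the edge from each vertex of $T_0$ to one of the two leaves it picked, chosen at random, and locate the merged vertex at that leaf. We get an invariant tree with vertex set $H$. Tree distances have not increased, and the edges at vertices of level $k$ still have $|e|\le Cu_k$. Hence (M1)--(M3) hold with $\iota$ and $\lambda$ the identity. Each vertex has one parent and boundedly many children.

Order the children of each vertex at random. Leave the first attached to its parent, and reattach each of the others to the preceding child. Conditions (M1)--(M3) persist, and each vertex $x$ now has $n(x)\le2$ children.

Let $\Gamma=H*\langle t\rangle$. Place independent copies of this tree on the left cosets of $H$, and add the edges $\{g,gt\}$. Each $x\in\Gamma$ carries two ends of these new edges. Simultaneously for all $x$, move one of these two ends to each child of $x$, at random. Contracting the trees on the cosets still gives the Bass--Serre tree, so the result is a tree on $\Gamma$. The vertex $x$ has degree
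\[ 1+n(x)+(2-n(x))+1=4. \]
The points $g$ and $gt$ are at tree distance at most $3$, so (M2) holds. Each end has moved along at most one edge, and each edge has been used once, so (M3) holds. Lemma~\ref{l:model}(3) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:critical}]
Take $q=p$ in Theorem~\ref{t:main}. Condition (N) becomes $p^2-(d+1)p+1<0$, which for $p\ge1$ means $p<p_d$. If $H$ is not virtually nilpotent and $p<p(H)$, then (F$'$) holds. If (F) holds, then $(\log\Fol_H(n))^p=o(n)$ because $\Fol_H$ is nondecreasing, and so $p\le p(H)$. Finally, by \eqref{e:cs}, a group of exponential growth never satisfies (F).
\end{proof}

\end{document}
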